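\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\G{\mathcal{G}}
\def\eps{\epsilon}
\def\inv{^{-1}}
\def\ol{\overline}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Shortening Hofer length in high dimensions]
{Shortening the Hofer length of Hamiltonian isotopies in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Calabi invariant obstructs the shortening of a Hamiltonian isotopy that is supported in a small ball. On surfaces there are infinitely many further obstructions. We show that in all sufficiently high dimensions there are none, up to a bounded error: an isotopy with zero Calabi invariant in a ball of capacity $a$ can be deformed, inside the ball of capacity $Ca$, to an isotopy of Hofer length at most $Ca$. In the same dimensions we show that every closed Lagrangian submanifold of a small ball, monotone tori included, has arbitrarily many pairwise disjoint Hamiltonian images. We deduce that the Hofer metric is not preserved by products with closed manifolds. For circle actions on monotone toric manifolds of dimension four or six, Polterovich's lower bound for the asymptotic Hofer norm becomes sharp in the limit of products with large tori.
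\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

To \emph{shorten} a Hamiltonian isotopy is to deform it, keeping its endpoints fixed, so that its Hofer length decreases. Karshon and Slimowitz~\cite{KS}, developing a trick of Polterovich, shorten a circle action by splitting its momentum map into commuting summands and moving the summands separately. They ask how much can be gained by shortening, in particular when the action is iterated many times. In this paper we show that in high dimensions such elementary moves achieve, locally and up to a bounded error, everything that volume allows. The precise statements are in Section~\ref{sec:new}.

\smallskip

Our results should be compared with the following ones.

\begin{enumerate}
\item
In $\R^{2n}$, the isotopies that are supported in a fixed ball can be shortened to bounded length. This is due to Sikorav~\cite{Sik}; see also~\cite{HZ}. His argument spreads the isotopy over many disjoint copies of the ball, so it needs unlimited room. In a manifold of finite volume it only divides the length by a fixed factor. Compare Khanevsky--Ziltener~\cite{KZ}.

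\item
In a closed manifold, an isotopy with displaceable support and large Calabi invariant cannot be made short. See Ostrover~\cite{Os}.

\item \label{item:links}
On surfaces, the Calabi invariant is far from being the only obstruction. Let $z\colon S^2\to[0,1]$ be the height function on the sphere of area one, and let $h(z)$ have mean zero. For every $k$, each isotopy that is homotopic to the time $t$ flow of $h(z)$ has length at least
$$ \frac{t}{k}\,\Big|\sum_{j=1}^k h\Big(\frac{j}{k+1}\Big)\Big| .$$
So every disc, however small, supports flows with zero Calabi invariant whose Hofer norm grows linearly. See~\cite{CGHS,CGHMSS,PS}. There are similar obstructions on certain products of two spheres~\cite{MS,PS}. Mak, Seyfaddini, and Smith~\cite{MSS} describe a strategy for finding such invariants in higher dimensions.

\item
Shortening is closely related to packing. A circle in a closed surface that bounds a disc has only boundedly many pairwise disjoint Hamiltonian images. In higher dimensions volume gives no bound for Lagrangian submanifolds, but Floer theory sometimes does~\cite{PS}. Bro\'ci\'c--Shelukhin~\cite{BS} and Schmitz~\cite{Sch} found Lagrangian tori with infinitely many disjoint images. Their constructions depend on irrational ratios of periods, so they do not apply to monotone tori. For packings by tori with integral periods see Hind--Kerman~\cite{HK} and Faisal~\cite{Fa}.

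\item
On a monotone manifold, the mixed action--Maslov invariant of a loop bounds its asymptotic Hofer norm from below. See Polterovich~\cite{Pol:loops,Pol}.
\end{enumerate}

\begin{Example} \label{ex:blowup}
The monotone blow-up of $\CP^2$ is the toric manifold whose polygon is given by $|y|\le 1$, $x\ge -1$, and $x+y\le 1$. The normalized momentum map $y+\frac16$ generates a circle action. Its $k$th iterate has length $2k$, and it cannot be shortened below $k/6$. We will see that, on the product with a large torus of high dimension, it can be shortened to $(\frac16+\eps)k$ for all large~$k$.
\end{Example}

Our new results hold above a certain dimension. They are, briefly, these.
\begin{enumerate}
\item[$\star$]
Theorem~\ref{thm:main} gives Sikorav's conclusion with a bounded amount of room, for all isotopies whose Calabi invariant is zero. So the obstructions of item~\eqref{item:links} have no local counterpart.
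\item[$\star$]
Theorem~\ref{thm:pack} and Corollary~\ref{cor:lag} show that no small Lagrangian submanifold obeys a packing bound. To our knowledge this was not known for any monotone Lagrangian submanifold of a ball.
\item[$\star$]
Theorem~\ref{thm:product} and its corollaries concern products with closed manifolds, and they include Example~\ref{ex:blowup}.
\end{enumerate}
The threshold dimension that comes out of the proof is large, and we have not computed it. The proof says nothing about low dimensions.

\bigskip

The paper is organized as follows.

\smallskip

Section~\ref{sec:prelim} fixes conventions. Section~\ref{sec:new} contains the statements and some questions.

\smallskip

Sections~\ref{sec:comm} and~\ref{sec:dyadic} contain the tools. Eliashberg and Polterovich~\cite{EP1} observed that the Hofer norm of a commutator is controlled by the energy needed to displace its support. Our starting point is that one commutator can act on many factors of a product at once, while a single factor suffices to displace it. Its Hamiltonian is then a sum of $N$ terms, and its cost does not depend on~$N$. This is where we use high dimension.

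\smallskip

In Section~\ref{sec:walls} we apply this at all scales of a dyadic grid. The cost at each scale can be concentrated near the walls of that scale, so the costs of different scales do not accumulate. In this way a large function can be traded for a function that is supported on tiny cells, together with a small multiple of a function with larger support. In Section~\ref{sec:shear} we undo the growth of the support with a shear, of the kind that underlies Chekanov's equivalences of product tori~\cite{Ch}. The outcome is a bound on \emph{positive} Hofer length.

\smallskip

In Section~\ref{sec:disjoin} we turn this one-sided bound into a packing, two dimensions higher. We use regions under graphs of Hamiltonians, as in Lalonde--McDuff~\cite{LM}; Edtmair~\cite{Ed} has used such regions to derive packings from algebraic relations in the Hamiltonian group. In Section~\ref{sec:proofs} we feed the packing into Sikorav's argument and obtain the two-sided bound. Section~\ref{sec:product} treats products and circle actions.

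\section{Preliminaries}
\label{sec:prelim}

\subsection*{Hamiltonian isotopies}
Let $(V,\omega)$ be a symplectic manifold. Unless we say otherwise, Hamiltonians are smooth, compactly supported, and not normalized. Our sign convention is $dH_t=-\iota(X_t)\omega$. We write $\phi_H^t$ for the flow of $H$. We write $\phi_H$ for the class of $\{\phi_H^t\}_{0\le t\le1}$ in the group $\G(V)$ of compactly supported Hamiltonian isotopies modulo deformations with fixed endpoints. The elements
$$ \phi_H\phi_K, \qquad \phi_K\inv\phi_H, \qquad b\,\phi_H\, b\inv $$
are generated, respectively, by
\begin{equation} \label{formulas}
H_t+K_t\circ(\phi_H^t)\inv, \qquad (H_t-K_t)\circ\phi_K^t, \qquad H_t\circ b\inv .
\end{equation}
Functions \emph{commute} if their Poisson bracket vanishes. If every $H_t$ commutes with every $K_s$, then $\phi_{H+K}=\phi_H\phi_K$. If the functions $H_t$ commute with each other, then $\phi_H$ is also generated by $\int_0^1H_t\,dt$.

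An element of $\G(V)$ is \emph{supported in} a set if it has a Hamiltonian that is supported there. Elements with disjoint supports commute. We write $[a,b]=aba\inv b\inv$. The Calabi invariant of $H$ is $\Cal(H)=\int_0^1\int_V H_t\,d\!\vol\,dt$.

\subsection*{Lengths}
For $a\in\G(V)$, taking infima over all $H$ with $\phi_H=a$, set
\begin{gather*}
\nu(a)=\inf\int_0^1(\max H_t-\min H_t)\,dt, \\
\|a\|=\inf\max_{t,x}|H_t(x)|, \qquad
\ell_+(a)=\inf\max_{t,x}H_t(x).
\end{gather*}
Thus $\nu$ is the Hofer norm on $\G(V)$. We use $\ell_+$ only on open manifolds; by reparametrization, it is the infimum of the positive Hofer lengths. The three quantities are subadditive and invariant under conjugation, and $\nu(a)\le2\|a\|$ and $\ell_+(a)\le\|a\|$. We abbreviate $\ell_+(\phi_H)$ to $\ell_+(H)$. By~\eqref{formulas},
\begin{equation} \label{lipschitz}
\|\phi_K\inv\phi_H\|\le\max|H-K|, \qquad \ell_+(H)\le\ell_+(K)+\max(H-K).
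\end{equation}
For commuting functions, $\ell_+(P+Q)\le\ell_+(P)+\ell_+(Q)$. The \emph{asymptotic norm} of a time-independent Hamiltonian is
$$ \nu_\infty(H)=\lim_{t\to\infty}\frac{\nu(\phi_{tH})}{t}. $$
It too is subadditive on commuting functions.

\subsection*{Order}
Following~\cite{EP2}, write $a\le b$ if $b\inv a$ has a non-positive Hamiltonian. This relation is transitive, and it is preserved by multiplication on either side. If $H\le K$ then $\phi_H\le\phi_K$. If $P$ and $Q$ commute and $\phi_P\le\phi_Q$, then $\ell_+(P-Q)=0$.

\subsection*{Polar coordinates and suspension}
Let $B^{2n}(a)=\{z\in\C^n \mid \pi|z|^2<a\}$, and let $D(a)=B^2(a)$. In the polar coordinates $z=\sqrt{\rho/\pi}\,e^{-2\pi it}$, the area form on $\C$ is $dt\wedge d\rho$. For a Hamiltonian $H_t$ with complete flow, defined for all $t\in\R$, the map
\begin{equation} \label{suspension}
\Sigma_H(x,t,\rho)=\big(\phi_H^t(x),\ t,\ \rho+H_t(\phi_H^t(x))\big)
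\end{equation}
preserves the form $\omega+dt\wedge d\rho$ on $V\times\R^2$.

\section{New results and further questions}
\label{sec:new}

There is an integer $n_0$ for which all the statements of this section hold.

\subsection*{Shortening in a ball}

\begin{Theorem} \label{thm:main}
For every $n\ge n_0$ there is a constant $C$ with the following property. Let $Y$ be a closed connected symplectic manifold, possibly a point, and let $a>0$. Every compactly supported Hamiltonian isotopy of $Y\times B^{2n}(a)$ whose Calabi invariant is zero can be deformed, with fixed endpoints and through compactly supported Hamiltonian isotopies of $Y\times B^{2n}(Ca)$, to an isotopy of Hofer length at most $Ca$.
\end{Theorem}

Some assumption on the Calabi invariant is needed, because this invariant, divided by the volume of $Y\times B^{2n}(Ca)$, bounds the length from below. For $n=1$ the statement is false, by item~\eqref{item:links} of the introduction.

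\begin{Remark}
On a closed manifold of dimension at least $2n_0$, it follows that every homogeneous quasimorphism that is Lipschitz for the Hofer norm vanishes on the kernel of the Calabi homomorphism of a small ball. It also follows that there is no analogue of the Weyl law of~\cite{CGHMSS}. Namely, let $c_k\colon\G(B^{2n}(C))\to\R$ be Lipschitz for $\nu$, uniformly in $k$. Suppose that each $c_k$ tends to zero on elements whose supports shrink to the origin. Every element of $\G(B^{2n}(1))$ is within distance $C$ of elements with arbitrarily small support, since the latter can have any Calabi invariant. So the $c_k$ are uniformly bounded on $\G(B^{2n}(1))$, and they cannot converge to $\Cal$.
\end{Remark}

\subsection*{Disjoining many copies of a set}

\begin{Theorem} \label{thm:pack}
For every $n\ge n_0$ there is a constant $C$ with the following property. Let $Z\subset B^{2n-2}(1)$ be compact, and let $k$ be a positive integer with $k\vol(Z)\le1$. Then there is a compactly supported Hamiltonian diffeomorphism $\tau$ of $B^{2n}(C)$ such that the sets
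$$ \tau^j\big(Z\times\ol{D(1)}\big), \qquad 0\le j\le k, $$
are pairwise disjoint.
\end{Theorem}

\begin{Corollary} \label{cor:lag}
Let $n\ge n_0$, and let $M$ be a $2n$ dimensional symplectic manifold that contains a Darboux ball $B^{2n}(Ca)$. Let $L\subset B^{2n}(a)$ be a closed Lagrangian submanifold, or any compact submanifold of codimension at least three. Then for every $k$ there is a Hamiltonian diffeomorphism $\tau$ of $M$ such that $L,\tau(L),\ldots,\tau^k(L)$ are pairwise disjoint.
\end{Corollary}

\begin{proof}
Rescale so that $a=1$. The projection $Z$ of $L$ to $\C^{n-1}$ has measure zero, and $L\subset Z\times D(1)$. Apply Theorem~\ref{thm:pack}.
\end{proof}

For example, a fixed ball contains arbitrarily many disjoint Hamiltonian images of the monotone torus $\partial D(1)\times\cdots\times\partial D(1)$.

\subsection*{Products and circle actions}
For a closed connected symplectic manifold $(X,\omega_X)$ and $A>0$, write $X_A=(X,A\omega_X)$. For a function $H$ on $M$, write $\nu_\infty(H;M\times X_A)$ for the asymptotic norm of its pullback to $M\times X_A$.

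\begin{Theorem} \label{thm:product}
Let $M$ and $X$ be closed connected symplectic manifolds, with $\dim X\ge2n_0$. Let $H\colon M\to\R$ have mean zero, and suppose that $H$ is a finite sum of pairwise commuting functions with displaceable supports. Then
$$ \lim_{A\to\infty}\nu_\infty(H;M\times X_A)=0. $$
\end{Theorem}

\begin{Corollary} \label{cor:unstable}
Let $\dim X\ge2n_0$ and $\eps>0$. For all large $A$, there is an element $a$ of $\G(S^2)$ such that $\nu(a\times\mathrm{id})<\eps\,\nu(a)$ on $S^2\times X_A$.
\end{Corollary}

\begin{proof}
By item~\eqref{item:links} of the introduction, a small disc in $S^2$ supports a function $H$ of mean zero with $\nu_\infty(H)>0$. Take $a=\phi_{tH}$ with $t$ large.
\end{proof}

\begin{Corollary} \label{cor:circle}
Let $M$ be a closed monotone toric manifold in which every toric fibre other than the monotone one is displaceable. Let $H$ be the normalized momentum map of a subcircle of the torus, and let $c$ be its value on the monotone fibre. Let $X$ be the standard torus of dimension $2n_0$. Then
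$$ \lim_{A\to\infty}\nu_\infty(H;M\times X_A)=|c|. $$
\end{Corollary}

The number $|c|$ is Polterovich's lower bound. By McDuff~\cite{McD}, the displaceability assumption always holds when $\dim M\le6$.

\subsection*{Further questions}
\begin{enumerate}
\item
What is the lowest dimension in which Theorem~\ref{thm:main} holds?
\item
In Corollary~\ref{cor:lag}, can $\tau$ be chosen independently of $k$? For monotone $L$ this would contradict Lagrangian Poincar\'e recurrence in a case that is not covered by~\cite{BS,Sch}.
\item
In high dimensions, is the Hofer norm bounded on the kernel of the Calabi homomorphism of every displaceable open set?
\item
Does Corollary~\ref{cor:circle} hold without the factor $X_A$?
\end{enumerate}

\section{Shortening a commutator}
\label{sec:comm}

The first two lemmas are known; see~\cite{EP1,Sik,BIP}.

\begin{Lemma} \label{lem:comm}
Let $a,b,\psi\in\G(V)$.
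\begin{enumerate}
\item
We have $\|[a,b]\|\le2\|b\|$. In particular, if a function $P$ commutes with $P\circ b\inv$, then $\|\phi_{P-P\circ b\inv}\|\le2\|b\|$.
\item
Suppose that $a$ is supported in $U$, that $b$ is supported in $U'$, and that $\psi(U)\cap U'=\emptyset$. Then
\begin{equation} \label{four}
[a,b]=(a\psi a\inv)\ \psi\inv\ (b\psi b\inv)\ \big(ba\,\psi\inv(ba)\inv\big),
\end{equation}
and so $\|[a,b]\|\le4\|\psi\|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first part follows from $[a,b]=(aba\inv)b\inv$. In the second part, $\psi a\inv\psi\inv$ commutes with $b$. Hence $[a,b]=[[a,\psi],b]$, which is~\eqref{four}.
\end{proof}

\begin{Lemma} \label{lem:sikorav}
Let $U\subset U'\subset V$. Suppose that $\psi$ displaces $U'$, that $\tau$ is supported in $U'$, and that $U,\tau(U),\ldots,\tau^k(U)$ are pairwise disjoint. If $H$ is supported in $U$, then
$$ \|\phi_H\|\le\tfrac1k\max|H|+4\|\psi\|. $$
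\end{Lemma}

\begin{proof}
Subdividing the time interval, write $\phi_H=a_1\cdots a_k$, where each $a_j$ has a Hamiltonian that is supported in $U$ and bounded by $\frac1k\max|H|$. Let $g=\prod_{j=0}^{k-1}\tau^j(a_{j+1}\cdots a_k)\tau^{-j}$. Computing separately on each $\tau^j(U)$, we get
$$ [g,\tau]=\phi_H\prod_{j=1}^k\tau^ja_j\inv\tau^{-j}. $$
The left side has norm at most $4\|\psi\|$. The last $k$ factors on the right have disjoint supports, so their product has norm at most $\frac1k\max|H|$.
\end{proof}

Next, we approximate a flow by commutators.

\begin{Lemma} \label{lem:path}
Let $V$ be connected, let $h\in C_c^\infty(V)$ have integral zero, and let $\eps>0$. There are functions $f_1,g_1,\ldots,f_r,g_r\in C_c^\infty(V)$ and a number $0<s_0\le1$ such that the Hamiltonian $h_s$ of the path
$$ c(s)=[\phi^s_{f_1},\phi^1_{g_1}]\cdots[\phi^s_{f_r},\phi^1_{g_r}] $$
satisfies $\int_Vh_s=0$ and $\|h_s-h\|_{C^1}<\eps$ for $|s|\le s_0$.
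\end{Lemma}

\begin{proof}
Because $V$ is connected, $h$ is a finite sum of functions of integral zero, each supported in a Darboux cube. Each of these is a sum of partial derivatives of functions that are supported in the cube. So $h=\sum_\alpha\{A_\alpha,B_\alpha\}$ with $A_\alpha,B_\alpha\in C_c^\infty(V)$. Take $f_\alpha=A_\alpha/\eps'$ and $g_\alpha=\pm\eps'B_\alpha$, and define $h_s$ by~\eqref{formulas}. Then $\int h_s=0$, and
$$ h_0=\sum_\alpha\big(f_\alpha-f_\alpha\circ(\phi^1_{g_\alpha})\inv\big). $$
With the appropriate sign, $h_0\to h$ in $C^1$ as $\eps'\to0$. Fix a small $\eps'$, and then choose $s_0$ by continuity.
\end{proof}

We now let these commutators act on several factors at once. Consider a product $V'\times W^N$, with projections $x_1,\ldots,x_N$ to $W$, and let $V\subset W$ be open. Call a function on the product \emph{passive} if, for each $i$, it is independent of $x_i$ on the set where $x_i\in V$. Passive functions commute with $f(x_i)$ for all $f\in C_c^\infty(V)$.

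\begin{Lemma} \label{lem:parallel}
Let $f_\alpha$, $g_\alpha$, and $h_s$ be as in Lemma~\ref{lem:path}. Let $\sigma$ and $\sigma'$ be passive functions, with $\sigma'=1$ near $\supp\sigma$, such that the Hamiltonians
$$ \sigma\sum_if_\alpha(x_i) \qquad\text{and}\qquad \sigma'\sum_ig_\alpha(x_i) $$
are compactly supported. Let $a_\alpha$ and $b_\alpha$ be the elements that they generate. Then $[a_1,b_1]\cdots[a_r,b_r]$ is generated by $\sigma\sum_ih_{t\sigma}(x_i)$.
\end{Lemma}

\begin{proof}
Let $e(s)$, $s\in\R$, be any compactly supported Hamiltonian isotopy of $V$ with $e(0)=\mathrm{id}$, and let $k_s$ be its Hamiltonian. Let $\widehat e$ be the isotopy that is generated by $\sigma\sum_ik_{t\sigma}(x_i)$. It preserves $\sigma$ and each set $\{x_i\in V\}$, and on this set it moves $x_i$ by $e(t\sigma)$. By~\eqref{formulas}, the map $e\mapsto\widehat e$ therefore respects products of isotopies. Also, $b_\alpha$ preserves $\sigma$, and on $\supp\sigma$ it moves each $x_i$ by $\phi^1_{g_\alpha}$. So conjugating $\widehat e$ by $b_\alpha$ corresponds to conjugating $e$ by $\phi^1_{g_\alpha}$. Hence the product of commutators is $\widehat c$.
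\end{proof}

The number $r$ does not depend on $N$.

\section{Dyadic cutoff functions}
\label{sec:dyadic}

Let $I=(0,1)^2$ and $\Pi=(-10,10)^2$. A \emph{cell of generation $k$} is one of the $4^k$ open dyadic squares of side $2^{-k}$ in $I$. We write $|R|$ for the generation of a cell $R$, and $x_R$ for its centre. Each cell has four \emph{children}.

A \emph{system of cutoffs}, of depth $L$ and width $\eta\le\frac1{16}$, consists of smooth functions $\chi_R\colon\R^2\to[0,1]$, for $|R|\le L$, with the following properties.
\begin{itemize}
\item
$\chi_R$ has compact support in $R$, and it equals one at those points of $R$ whose distance from $\partial R$ is at least $\eta$.
\item
$\chi_R=1$ near the support of $\chi_{R'}$, for every child $R'$ of $R$.
\item
Cutoffs of the same generation are translates of each other.
\end{itemize}
Systems exist for all $L$ and $\eta$: choose the cutoffs of generation $L$ first. The functions of a system commute with each other. Set
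$$ \Delta_R=\chi_R-\sum_{R'\text{ child of }R}\chi_{R'}, \qquad u_k=\sum_{|R|=k}\chi_R, \qquad D_k=\sum_{|R|=k}\Delta_R, $$
with $\Delta_R=\chi_R$ when $|R|=L$. Then $\Delta_R\ge0$, and $D_k=u_k-u_{k+1}$ for $k<L$, and $\sum_{k\ge m}D_k=u_m\le1$.

\subsection*{Averaging}
Let $x$ denote the coordinate on the first factor of $\Pi\times V'$. Given pairwise commuting functions $c_R\in C_c^\infty(V')$, we define the \emph{average} of $P=\sum_Rc_R\,\chi_R(x)$ to be
$$ \av P=\sum_Rc_R\,4^{-|R|}u_{|R|}(x). $$
We use the same notation for constant coefficients. Note that $\av{\Delta_R}=4^{-|R|}D_{|R|}$.

\begin{Lemma} \label{lem:average}
If only cells of generation at least $m$ occur in $P$, then $\|\phi_{P-\av P}\|\le80\cdot2^{-m}$.
\end{Lemma}

\begin{proof}
Consider the terms of one generation $k$. They contribute $\sum(c_R-\ol c)\chi_R$ to $P-\av P$, where $\ol c$ is the mean of the coefficients. Using the means over rows of cells, we split this into a part whose coefficients sum to zero along each row and a part whose coefficients sum to zero along each column.

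The first part equals $P'-P'\circ b\inv$, where $b$ translates $x$ horizontally by $2^{-k}$ and the coefficients of $P'$ are the partial sums along rows. After cutting off its linear Hamiltonian, we have $\|b\|\le10\cdot2^{-k}$. The second part is similar. All these functions commute. By Lemma~\ref{lem:comm}, generation $k$ contributes at most $40\cdot2^{-k}$ to the norm.
\end{proof}

\subsection*{Majorizing a function of integral zero}
For $g\in C_c^\infty(I)$, let $g^{(m)}\in C_c^\infty(I)$ be the function $x\mapsto g(2^mx\bmod\Z^2)$. Its restriction to each cell of generation $m$ is a rescaled copy of $g$, and the flow of $4^{-m}g^{(m)}$ is the rescaled flow of $g$. For an integer $q\ge4$, set
$$ S_m=\sum_{k=m}^L\min(1,2^{m+q-k})\,D_k. $$
Summing first over $m$, we find that
\begin{equation} \label{sumS}
\sum_{m\ge0}S_m\le q+2.
\end{equation}

\begin{Lemma} \label{lem:major}
Let $g\in C_c^\infty(I)$ have integral zero and Lipschitz constant at most $2^qA$. Suppose that $p:=m+q\le L$. There is a linear combination $E$ of the cutoffs, whose coefficients depend smoothly on $g$, such that
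\begin{enumerate}
\item[(i)] $E=Au_m$ where $u_p=0$;
\item[(ii)] $E\ge\min(A,g^{(m)})$ where $u_p>0$;
\item[(iii)] $\av E\le2AS_m$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $|R|=k\ge p$, let $M_R=g^{(m)}(x_R)+2^{p-k}A$. On $R$ we have
$$ g^{(m)}\le M_R\le g^{(m)}+2\cdot2^{p-k}A. $$
Take
$$ E=A(u_m-u_p)+\sum_{|R|\ge p}M_R\Delta_R. $$
Property (i) is clear. Where $u_p>0$ we have $u_m=1$, so $E$ is a convex combination of $A$ and of numbers $M_R$ for cells $R$ that contain the point. This gives (ii). Because $g^{(m)}$ has integral zero, the mean of the $M_R$ over generation $k$ is at most $2\cdot2^{p-k}A$. This gives (iii).
\end{proof}

\subsection*{Flows over small cells}

\begin{Lemma} \label{lem:thin}
Let $V$ be connected. Let $h_t^y$, for $(t,y)\in[0,1]\times\ol I$, be a smooth family of functions on $V$, of integral zero and supported in a common compact set. For each cell $R$ of generation $J$, let $\lambda_R\colon\Pi\times V'\to[0,1]$ be a smooth function with compact support in $R\times V'$. Let
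$$ G_t=\sum_{|R|=J}\lambda_R\,h_t^{x_R} \qquad\text{on } V\times\Pi\times V'. $$
Then $\|\phi_G\|\to0$ as $J\to\infty$, uniformly in the choice of the $\lambda_R$.
\end{Lemma}

\begin{proof}
Fix $\eps>0$. Choose a finite subset of the family that is $\eps$-dense in the uniform norm, and apply Lemma~\ref{lem:path} to its members. We may use the same $r$ and $s_0$ for all of them. Divide $[0,1]$ into $k$ equal intervals, with $1/k\le s_0$, on each of which $h_t^y$ varies by less than $\eps$. None of these choices involves~$J$.

Fix one of the intervals. For each $R$, choose a member of the finite subset that is within $2\eps$ of $h_t^{x_R}$ on the interval. Apply Lemma~\ref{lem:parallel} to it, with $N=1$, with $\sigma=\lambda_R/k$, and with $\sigma'$ a cutoff function on $R\times V'$. Different cells give disjoint supports. So we can combine the commutators for all the cells in even columns, and likewise for odd columns. By~\eqref{lipschitz}, the flow of $G$ over the interval is within $3\eps/k$ of the resulting product of $2r$ commutators.

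The support of each commutator is displaced by the horizontal translation by $2^{-J}$. By Lemma~\ref{lem:comm}, $\|\phi_G\|\le3\eps+80kr\,2^{-J}$.
\end{proof}

\section{Shortening along the walls of a grid}
\label{sec:walls}

We work on $V'\times\Pi^N$, with coordinates $x_1,\ldots,x_N$ on the last $N$ factors. The word ``passive'' refers to the subset $I$ of $\Pi$. Given a system of cutoffs, write
$$ U_l^{ij}=u_l(x_i)\,u_l(x_j). $$

\begin{Proposition} \label{prop:walls}
For every $0<\theta<1$ there is an integer $N_0$ with the following property. For all $N\ge N_0$ and $J\ge3$ there is a system of cutoffs, of depth at least $J$, such that
\begin{equation} \label{walls}
\ell_+\Big(\Theta\sum_{i\ne j}\big(U_2^{ij}-U_J^{ij}-\theta\big)\Big)\le CN^2
\end{equation}
for every passive function $\Theta\ge0$ with compact support. Here $C$ is an absolute constant.
\end{Proposition}

The bound depends neither on $J$ nor on the size of $\Theta$.

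\begin{proof}
\emph{Step 1: choices.}
Let $R_0=(\frac14,\frac12)^2$, and let $\Gamma_0$ be the union of the boundaries of its children. Fix $F\in C_c^\infty(I)$, of integral zero, whose time-one map translates $R_0$ onto the adjacent cell to its right. Let $A$ bound both $|F|$ and its Lipschitz constant.

For small $\delta>0$ there is a function $h\in C_c^\infty(I)$, of integral zero and with Lipschitz constant $O(1/\delta)$, such that $h\ge-\delta/2$ everywhere and $h\ge3/2$ on $\Gamma_0$. To obtain it, take a non-negative function that equals $2$ on $\Gamma_0$ and is supported within a small multiple of $\delta$ from $\Gamma_0$, and subtract a multiple of a fixed bump function. Lemma~\ref{lem:path} gives $r$, $s_0$, $f_\alpha$, $g_\alpha$, and $h_s$ such that, for $0\le s\le s_0$,
\begin{itemize}
\item $h_s\ge-\delta$ everywhere, and $h_s\ge1$ on a fixed neighbourhood of $\Gamma_0$;
\item the Lipschitz constant of $h_s$ is at most $2^q\delta$, where $q=O(\log(1/\delta))$ is an integer, $q\ge4$.
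\end{itemize}
Choose first $\delta$, and then $N_0\ge2$, so that
\begin{equation} \label{choice}
(q+2)\Big(2\delta+\frac{8rA}{Ns_0}\Big)\le2^{-10}\theta \qquad\text{for all } N\ge N_0 .
\end{equation}

For $2\le l<J$, write $m=l-2$ and $p=m+q$. Call a cell of generation $l$ \emph{marked} if it sits in its cell of generation $m$ as $R_0$ sits in $I$. For a system of depth $L=J+q$, let $v_l$ be the sum of the $\chi_R$, and $W_l$ the sum of the $\Delta_R$, over the marked cells of generation $l$. Then
\begin{equation} \label{sixteen}
\av{v_l}=\tfrac1{16}u_l, \qquad \av{W_l}=\tfrac1{16}D_l .
\end{equation}
Choose the width of the system so small that, for all these $l$ and all $0\le s\le s_0$, we have $u_m=1$ on the supports of $F^{(m)}$ and $h_s^{(m)}$, and $h_s^{(m)}\ge1$ on the support of $W_l$.

Fix $l$. Apply Lemma~\ref{lem:major} to $\pm F$, with the constant $A$, to obtain $E^\pm$. Apply it to $-h_s$, with the constant $\delta$, to obtain $E_s$. We have $W_l-h_s^{(m)}\le\delta u_m$ everywhere, and $W_l=0$ where $u_p>0$. Therefore
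\begin{equation} \label{minorant}
h_s^{(m)}\ge W_l-E_s .
\end{equation}

Let $\zeta$ be a passive function with compact support and values in $[0,1]$ that equals one near $\supp\Theta$. The functions $\Theta$, $\zeta$, and $\chi_R(x_i)$ commute with each other. Let $\mathcal A$ consist of the compactly supported functions that can be expressed smoothly in terms of them. Any two elements of $\mathcal A$ commute.

\smallskip
\emph{Step 2: one product of commutators.}
Let $\beta\colon\R\to[0,1]$ be smooth, equal to zero on $(-\infty,0]$, and equal to one on $[1,\infty)$. Put $T=4^{-m}s_0$. For $k\ge0$, let
$$ \lambda_k=\beta(\Theta/T-k). $$
Let $\lambda_k'=\lambda_{k-2}$ for $k\ge2$, and $\lambda'_0=\lambda_1'=\zeta$. These functions are passive, only finitely many of them are non-zero, and $\lambda_k'=1$ near $\supp\lambda_k$. Moreover,
\begin{equation} \label{stairs}
\Theta-T\ \le\ T\sum_k\lambda_k\ \le\ T\sum_k\lambda_k'\ \le\ \Theta+3 .
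\end{equation}

Fix $k$, and fix an index $j$. Let $v'$ be a function that is supported in the marked cells of generation $l$ and equals one near $\supp v_l$. Apply Lemma~\ref{lem:parallel} to the coordinates $x_i$ with $i\ne j$, to the rescaled functions $4^{-m}f_\alpha^{(m)}$ and $4^{-m}g_\alpha^{(m)}$, and to
$$ \sigma=s_0\lambda_k\,v_l(x_j), \qquad \sigma'=\zeta\,v'(x_j). $$
The resulting element $\Phi=[a_1,b_1]\cdots[a_r,b_r]$ is generated by
$$ 4^{-m}\sigma\sum_{i\ne j}h^{(m)}_{t\sigma}(x_i)\ \ge\ 4^{-m}\sigma\sum_{i\ne j}(W_l-E_{t\sigma})(x_i), $$
where we used~\eqref{minorant}. For each $t$ the right side is in $\mathcal A$, so we may replace it by its integral over $t$. Thus
\begin{equation} \label{lower}
\phi_P\le\Phi, \qquad\text{where}\quad P=4^{-m}\sum_{i\ne j}\Big(\sigma W_l(x_i)-\int_0^\sigma E_s(x_i)\,ds\Big).
\end{equation}

We now bound $\Phi$ from above. Let $\psi$ be generated by $4^{-m}\lambda_k'F^{(m)}(x_j)$. On the support of $a_\alpha$ we have $\lambda'_k=1$, so there $\psi$ moves $x_j$ from a marked cell to an unmarked one. Hence $\psi$ disjoins the support of $a_\alpha$ from that of $b_\alpha$. By~\eqref{four}, $\Phi$ is a product of $2r$ conjugates of $\psi$ and $2r$ conjugates of $\psi\inv$, and the conjugating elements lie in the group that is generated by the $a_\alpha$ and $b_\alpha$.

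Each element $d$ of this group preserves the functions $\lambda_k'$ and $u_m(x_j)$. It also fixes the coordinate $x_j$ wherever $u_p(x_j)>0$, because near such points the Hamiltonians of $a_\alpha$ and $b_\alpha$ are independent of $x_j$. Since $|F^{(m)}|\le Au_m$, parts (i) and (ii) of Lemma~\ref{lem:major} give
$$ \big(\pm\lambda_k'F^{(m)}(x_j)\big)\circ d\ \le\ \lambda_k'E^\pm(x_j). $$
Therefore
\begin{equation} \label{upper}
\Phi\le\phi_{P'}, \qquad\text{where}\quad P'=2r\,4^{-m}\lambda_k'\,(E^++E^-)(x_j).
\end{equation}
By~\eqref{lower} and~\eqref{upper}, $\ell_+(P-P')=0$.

\smallskip
\emph{Step 3: summing and averaging.}
Add the functions $P-P'$ over all $k$, $j$, and $l$. They belong to $\mathcal A$, so their sum also has $\ell_+=0$. Write the sum as $\sum_{i\ne j}P_{ij}-\sum_iQ_i$. Here
$$ P_{ij}=\sum_{l=2}^{J-1}\Theta_l\,W_l(x_i)\,v_l(x_j), $$
where $\Theta_l$ is the function $T\sum_k\lambda_k$ for the given $l$, and $Q_i$ collects the terms that involve $E_s(x_i)$ or $E^\pm(x_i)$.

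The function $Q_i$ is a combination of the $\chi_R(x_i)$. Its coefficients commute, and they are independent of $x_i$ for $x_i\in I$. So Lemma~\ref{lem:average} applies to $Q_i$ in the variable $x_i$. In the same way it applies to $P_{ij}$, first in $x_i$ and then in $x_j$. Denote the resulting averages by $\ol Q_i$ and $\ol P_{ij}$. Each application changes $\ell_+$ by at most $80$, so
\begin{equation} \label{averaged}
\ell_+\Big(\sum_{i\ne j}\ol P_{ij}-\sum_i\ol Q_i\Big)\le160N^2 .
\end{equation}

We have $U_l^{ij}-U_{l+1}^{ij}\le D_l(x_i)u_l(x_j)+D_l(x_j)u_l(x_i)$. With~\eqref{sixteen} and~\eqref{stairs}, this gives
$$ \sum_{i\ne j}\ol P_{ij}=2^{-8}\sum_{i\ne j}\sum_l\Theta_lD_l(x_i)u_l(x_j)\ \ge\ 2^{-9}\,\Theta\sum_{i\ne j}\big(U_2^{ij}-U_J^{ij}\big)-N^2. $$
On the other hand, by Lemma~\ref{lem:major}(iii), \eqref{stairs}, \eqref{sumS}, and~\eqref{choice},
$$ \ol Q_i\ \le\ (\Theta+3)\Big(2N\delta+\frac{8rA}{s_0}\Big)\sum_mS_m(x_i)\ \le\ 2^{-10}\theta N(\Theta+3). $$
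Substitute these bounds into~\eqref{averaged}, using~\eqref{lipschitz} and $N^2\le2N(N-1)$. We obtain~\eqref{walls} with $2^{-9}\Theta$ in place of $\Theta$. Since $\Theta$ was arbitrary, the proposition follows.
\end{proof}

\section{Shortening a function of bounded integral}
\label{sec:shear}

The term $\theta\Theta$ in~\eqref{walls} is small, but it has larger support than $\Theta U_2^{ij}$. To absorb it we use two auxiliary coordinates $w=(w_1,w_2)\in\Pi^2\subset\C^2$.

Let $(t,\rho)$ be polar coordinates on $\Pi$ around the point $(\frac38,\frac38)$, and put $\rho_1=1/100$. In every system of cutoffs, $u_2=1$ on $\{\rho\le\rho_1\}$. Fix a function $\chi\colon\Pi\to[0,1]$ that depends only on $\rho$, equals one for $\rho\le3$, and is supported in $\{\rho<4\}$. Then $\chi=1$ on $I$.

\begin{Lemma} \label{lem:shear}
There are constants $K>1$ and $C$, and a function $\varpi\in C_c^\infty(\Pi^2)$ with values in $[0,1]$ that equals one on a non-empty open set, with the following property. For every system of cutoffs of depth at least two, and every non-negative $\gamma\in C_c^\infty(V')$, we have
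$$ \ell_+\big(\gamma\,\varpi(w)\,\chi(x)\,(1-Ku_2(x))\big)\le C \qquad\text{on } V'\times\Pi^2\times\Pi. $$
\end{Lemma}

\begin{proof}
Let $d(w)=\pi|w_1|^2-\pi|w_2|^2$. The function $-d$ generates a loop in $SU(2)$. Choose a smooth homotopy of based loops in $SU(2)$ from the constant loop to this one, and apply~\eqref{suspension} to their quadratic Hamiltonians. This gives a symplectic isotopy of $\C^2\times\R/\Z\times\R$. It is Hamiltonian, because it fixes $\{w=0\}$ pointwise. It preserves $|w|$, and it changes $\rho$ by $O(|w|^2)$. Its final map preserves $|w_1|$ and $|w_2|$ and replaces $\rho$ by $\rho-d(w)$.

So, for small $\eps_0>0$, cutting off gives an element $b$ of $\G(\Pi^3)$ that agrees with this final map on $\{\pi|w|^2\le\eps_0,\ \rho_1/2\le\rho\le5\}$. Let $\varpi$ be a function of $|w_1|$ and $|w_2|$, as in the statement, that is supported in $\{\pi|w|^2<\eps_0,\ d>\eps_0/2\}$.

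Choose a smooth function $f\ge0$ that is supported in $(\rho_1/2,5)$, is non-increasing on $[\rho_1,\infty)$, and has $f'\le-2/\eps_0$ on $[\rho_1,\frac92]$. Let $K=1+\max f$. Considering separately $\rho\ge\rho_1$ and $\rho\le\rho_1$, we see that
$$ f(\rho)-f(\rho+d)\ \ge\ \chi\,(1-Ku_2) \qquad\text{for } \eps_0/2\le d\le\eps_0. $$

Extend $b$ to $V'\times\Pi^3$ by multiplying its Hamiltonian by a cutoff function that equals one near $\supp\gamma$. For $P=\gamma\varpi f(\rho)$ we have $P\circ b\inv=\gamma\varpi f(\rho+d)$, and these two functions commute. The lemma follows from Lemma~\ref{lem:comm} and~\eqref{lipschitz}.
\end{proof}

The constant $K$ does not depend on the dimension of $V'$. From now on, $N_0$ is the integer that Proposition~\ref{prop:walls} provides for $\theta=1/(2K^2)$.

\begin{Proposition} \label{prop:positive}
Let $N\ge N_0$. On $\Pi^{N+3}$, with coordinates $(y,w,x_1,\ldots,x_N)$, let $\mu=\varpi(w)\chi(x_1)\cdots\chi(x_N)$. There is a constant $C_N$ such that
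$$ \ell_+\big(\kappa(y)\,\mu\big)\le C_N $$
for every non-negative $\kappa\in C_c^\infty(I)$ with $\int\kappa\le1$.
\end{Proposition}

\begin{proof}
Let $c=2/(N(N-1))$, and let $\Theta=c\kappa\mu$. This function is passive. Choose $\kappa_0\in C_c^\infty(I)$ with $0\le\kappa_0\le2$ and $\int\kappa_0=\int\kappa$.

Apply Lemma~\ref{lem:thin}, with $V=I$ in the $y$ plane, to the single function $cK^2(\kappa-\kappa_0)$ and to $\lambda_R=\mu\,\chi_R(x_i)\,u_J(x_j)$. If $J$ is large enough, depending on $\kappa$, then for every system of cutoffs we get $\ell_+(cK^2(\kappa-\kappa_0)\mu\,U_J^{ij})\le1$. By~\eqref{lipschitz},
\begin{equation} \label{first}
\ell_+\big(K^2\Theta\,U_J^{ij}\big)\le1+2K^2.
\end{equation}
Fix such a $J$. Proposition~\ref{prop:walls} gives a system for which
\begin{equation} \label{second}
\ell_+\Big(K^2\Theta\sum_{i\ne j}\big(U_2^{ij}-U_J^{ij}-\theta\big)\Big)\le CN^2.
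\end{equation}
Next,
$$ \Theta\,(1-K^2U_2^{ij})=\Theta\,(1-Ku_2(x_i))+K\Theta\,u_2(x_i)\,(1-Ku_2(x_j)), $$
and Lemma~\ref{lem:shear} applies to each summand. So
\begin{equation} \label{third}
\ell_+\big(\Theta\,(1-K^2U_2^{ij})\big)\le2C.
\end{equation}
All these functions commute. The function in~\eqref{second}, plus the functions in~\eqref{first} and~\eqref{third} for all $i\ne j$, equals $N(N-1)(1-K^2\theta)\,\Theta$, which is $\kappa\mu$.
\end{proof}

\section{Disjoining copies of a thin set}
\label{sec:disjoin}

\begin{Lemma} \label{lem:graph}
Let $\Omega\subset\R^{2n}$ be a bounded convex open set that contains the origin. Let $Z\subset\Omega$ be compact, and let $k\ge1$. Suppose that $H\in C_c^\infty(\Omega)$ is non-negative, that $H>10k$ on $Z$, and that $\ell_+(H)<c$ in $\Omega$. Then there is an element $\tau$ of $\G(\Omega\times D(c+4))$ such that the sets $\tau^j(Z\times\ol{D(1)})$, $0\le j\le k$, are pairwise disjoint.
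\end{Lemma}

\begin{proof}
Choose $G\le c$ with $\phi_G=\phi_H$. After reparametrizing, we may assume that $G$ is one-periodic in time. Let $Q\in C_c^\infty(\Omega)$ take values in $[0,c]$, equal $c$ on the support of $G$, and be non-increasing along rays from the origin. The loop $\lambda_t=\phi_H^t(\phi_G^t)\inv$ is contractible. Let $E$ be the Hamiltonian of
$$ \lambda_t\,\phi_Q^t=\phi_H^t\circ\big((\phi_G^t)\inv\phi_Q^t\big). $$
It is one-periodic, and $E\ge H$ because $Q\ge G$.

We claim that $E$ can be joined to $Q$ through one-periodic Hamiltonians $E^s\ge-1$ that are compactly supported in $\Omega$ and all have the same time-one map. For $0<r\le1$, conjugation by the dilation $x\mapsto rx$ replaces a Hamiltonian $F$ by $F_{(r)}(x)=r^2F(x/r)$. Let $\lambda^{(r)}$ be the conjugate of $\lambda$. Then
$$ \lambda_t^{(r)}\phi_Q^t=\phi^t_{E_{(r)}}\circ\big((\phi^t_{Q_{(r)}})\inv\phi_Q^t\big), $$
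and this isotopy has a non-negative Hamiltonian, because $Q_{(r)}\le Q$. If $r$ is small, the conjugate of a fixed contraction of $\lambda$ contracts $\lambda^{(r)}$ through based loops whose Hamiltonians are at least $-1$. So we first decrease $r$ and then contract the loop. This proves the claim.

With $E^0=E$, the maps $\Sigma_{E^s}\circ\Sigma_{E^0}\inv$ descend to a symplectic isotopy of $\Omega\times\R/\Z\times\R$. It is the identity near $\partial\Omega$, so it has a Hamiltonian that vanishes there, and this Hamiltonian is independent of $\rho$. The isotopy carries the hypersurface $\{\rho=4+E^0\}$ to $\{\rho=4+E^s\}$, and these hypersurfaces lie in $\{\rho\ge3\}$. Multiply the Hamiltonian by a function of $\rho$ that vanishes for $\rho\le2$ and equals one for $\rho\ge\frac52$, and view $(t,\rho)$ as polar coordinates. We obtain a symplectomorphism $\Psi$ of $\Omega\times\C$ that is the identity on $\Omega\times D(2)$ and carries $\{\rho<4+E\}$ onto $\{\rho<4+Q\}$. In particular,
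$$ \Psi\big(\{H>10k\}\times D(10k)\big)\subset\Omega\times D(c+4). $$

The disc $D(10k)$ has a compactly supported Hamiltonian diffeomorphism whose powers $0,\ldots,k$ move $\ol{D(1)}$ to disjoint positions: take a suitable conjugate of a cut-off rotation by $2\pi/(k+1)$. Multiply its Hamiltonian by a function on $\Omega$ that equals one near $Z$ and is supported in $\{H>10k\}$. Push the product forward by $\Psi$, and let $\tau$ be the element that it generates. Since $\Psi$ fixes $Z\times\ol{D(1)}$, this $\tau$ is as required.
\end{proof}

\begin{Corollary} \label{cor:grid}
For every $n\ge N_0+4$ there is a ball $B\subset\R^{2n}$, containing $[0,1]^{2n}$, with the following property. For every compact $\Gamma\subset[0,1]^2$ of measure zero and every $k$, there is a $\tau\in\G(B)$ such that the sets $\tau^j(\Gamma\times[0,1]^{2n-2})$, $0\le j\le k$, are pairwise disjoint.
\end{Corollary}

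\begin{proof}
Let $N=n-4$, and let $B'$ be a closed ball in $\Pi^{N+2}$ on which $\mu=1$. If $\Gamma\subset I$ is compact and has measure zero, there is a non-negative $\kappa\in C_c^\infty(I)$ with $\int\kappa\le1$ and $\kappa>10k$ on $\Gamma$. By Proposition~\ref{prop:positive} and Lemma~\ref{lem:graph}, the conclusion holds for the set $\Gamma\times B'\times\ol{D(1)}$ in the domain $\Pi^{N+3}\times D(C_N+5)$. This domain depends on neither $\Gamma$ nor $k$. Now choose a closed cube in $I\times B'\times D(1)$, and carry it to the unit cube by a translation and a dilation.
\end{proof}

\section{Shortening in a ball}
\label{sec:proofs}

Set $n_0=N_0+5$. In this section we prove Theorem~\ref{thm:main} for all $n\ge n_0-1$, and we deduce Theorem~\ref{thm:pack}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescaling the symplectic form changes $Y$ into another closed manifold. So it is enough to prove the following statement.
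\begin{quotation}
There are a ball $B^+\subset\R^{2n}$ and a constant $C$, depending only on $n$, such that $\|\phi_H\|\le C$ in $\G(Y\times B^+)$ whenever $H$ is supported in $Y\times(0,1)^{2n}$ and $\Cal(H)=0$.
\end{quotation}
Let $B$ be as in Corollary~\ref{cor:grid}. Let $\psi$ be a compactly supported Hamiltonian isotopy of $\R^{2n}$ that displaces $B$. Let $B^+$ contain $\Pi^n$ and the support of $\psi$.

Write $Y\times(0,1)^{2n}=I\times V$, with coordinates $(y,x)$. Choose $\beta\in C_c^\infty(V)$, of integral one, that is constant near the projection of $\supp H$ to $V$. Put
$$ m_t(y)=\int_VH_t(y,\cdot), \qquad h_t^y=H_t(y,\cdot)-m_t(y)\,\beta. $$
Each function $h_t^y$ has integral zero and commutes with $\beta$. For a system of cutoffs of depth $J$, with $y_R$ denoting the centre of $R$, consider
$$ G_t=\sum_{|R|=J}\chi_R(y)H_t(y_R,x)=\sum_{|R|=J}\chi_R(y)\,h_t^{y_R}(x)+\beta(x)\sum_{|R|=J}m_t(y_R)\,\chi_R(y). $$
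The two sums on the right commute. By Lemma~\ref{lem:thin}, the first generates an element whose norm tends to zero as $J\to\infty$. The second may be replaced by its integral over $t$. By Lemma~\ref{lem:average}, it generates an element within $80\cdot2^{-J}$ of the one generated by $\ol m\,\beta\,u_J$, where
$$ \ol m=4^{-J}\sum_{|R|=J}\int_0^1m_t(y_R)\,dt. $$
This is a Riemann sum for $\Cal(H)=0$. Also, $G-u_JH$ tends uniformly to zero. So we can fix $J$ such that, for every system of depth $J$,
\begin{equation} \label{Gsmall}
\|\phi_G\|\le1 \qquad\text{and}\qquad |G-u_JH|\le1.
\end{equation}

Let $\Gamma$ be the union of the boundaries of the cells of generation $J$, and let $k\ge\max|H|$. Take $\tau$ from Corollary~\ref{cor:grid}, and let it act trivially on $Y$. By compactness, if the width of the system is small enough, then the set
$$ U=\big(I\cap\supp(1-u_J)\big)\times V $$
has pairwise disjoint images under $\tau^0,\ldots,\tau^k$.

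Let $H'=G+(1-u_J)H$. By~\eqref{Gsmall} and~\eqref{lipschitz}, $\|\phi_{H'}\inv\phi_H\|\le1$. The element $\phi_G\inv\phi_{H'}$ is generated by $((1-u_J)H_t)\circ\phi_G^t$. This Hamiltonian is bounded by $k$. It is supported in $U$, because the flow of $G$ preserves $u_J(y)$ and the set $I\times V$. Lemma~\ref{lem:sikorav} gives $\|\phi_G\inv\phi_{H'}\|\le1+4\|\psi\|$. Altogether,
\[ \|\phi_H\|\le3+4\|\psi\|. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Because $\vol(Z)\le1/k$, there is a non-negative function $H\in C_c^\infty(B^{2n-2}(1))$ with $H>10k$ on $Z$ and $\int H\le20$. Subtracting a bounded multiple of a fixed bump function makes its integral zero. By the statement that we just proved, in dimension $2n-2$, and by~\eqref{lipschitz}, we have $\ell_+(H)<c$ in a ball $\Omega$, where $c$ and $\Omega$ depend only on $n$. Apply Lemma~\ref{lem:graph}.
\end{proof}

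\section{Shortening on a product}
\label{sec:product}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Write $H=\sum_jH_j$, where the $H_j$ are non-zero and commute, and where $\psi_j\in\G(M)$ displaces a neighbourhood $U_j$ of $\supp H_j$. Let $2n=\dim X$. Choose a Darboux ball $B^{2n}(Ca)$ in $X$, and a function $\xi$ on $X$, of mean one, that is supported in $B^{2n}(a)$. Put $h=1-\xi$. On $M\times X_A$ we have a decomposition into commuting functions,
$$ H=H\xi+\sum_jH_jh. $$
The function $H\xi$ has integral zero. By Theorem~\ref{thm:main}, with $Y=M$, we have $\nu_\infty(H\xi)=0$ for every $A$.

Fix $\eps>0$, and apply Lemma~\ref{lem:path} to $h$ on $X$. On $X_A$, the same isotopies are generated by $Af_\alpha$, $Ag_\alpha$, and $Ah_s$. Apply Lemma~\ref{lem:parallel} with $N=1$, with $\sigma=s_0H_j/\max|H_j|$, and with $\sigma'$ a cutoff function on $U_j$. We obtain a product of $r$ commutators, of norm at most $4r\|\psi_j\|$. Its Hamiltonian $A\sigma h_{t\sigma}$ is within $As_0\eps$ of $TH_jh$, where $T=As_0/\max|H_j|$. Hence
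$$ \nu_\infty(H_jh)\ \le\ \frac{2\,\|\phi_{TH_jh}\|}{T}\ \le\ 2\max|H_j|\,\Big(\eps+\frac{4r\|\psi_j\|}{As_0}\Big). $$
Let $A\to\infty$, and then let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
Let $L$ be the monotone fibre, and let $\eps>0$. Multiply $H$ by a torus invariant cutoff function that is supported very close to $L$, and correct the mean by a small invariant function that is supported away from $L$. This gives an invariant function $H'$, of mean zero, that equals $H$ near $L$ and satisfies $\max H'-\min H'<|c|+\eps$.

By a partition of unity on the momentum polytope, $H-H'$ is a sum of invariant functions with displaceable supports. Invariant functions commute. So Theorem~\ref{thm:product} gives
$$ \limsup_{A\to\infty}\nu_\infty(H;M\times X_A)\le|c|+\eps. $$

The opposite inequality is known. By Entov--Polterovich~\cite{EnP}, $L$ is heavy in $M$, and products of heavy sets are heavy, so $L\times X_A$ is heavy. The homogenized spectral invariants of $H$ and $-H$ are therefore at least $c$ and $-c$, respectively. Since $H$ is normalized, both are lower bounds for $\nu_\infty(H;M\times X_A)$.
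\end{proof}

\end{document}
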